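\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\qed}{\hspace{0.1in}\rule{1.5mm}{3.5mm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\def\proof{\smallskip\noindent{\bf Proof:} }
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\D{\mathcal D}
\def\U{\mathcal U}
\def\<{\langle}
\def\>{\rangle}

\title{On the soficity of two-dimensional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\noindent{\bf Abstract.} We prove that the fundamental group of a
$2$-complex with vanishing second $\ell^2$-Betti number is sofic, and that
so are all of its probability measure preserving actions. In particular,
every group of deficiency one with vanishing first $\ell^2$-Betti number
is sofic.

\section{Introduction}
Soficity goes back to Gromov \cite{Gro} and Weiss \cite{Wei}. Elek and
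Szab\'o \cite{ES} showed that it survives free products and extensions
with amenable quotient. We now know that some groups are not sofic
\cite{OAI}, even among the groups with a finite two-dimensional classifying
space \cite{LM}. On the positive side, Son \cite{Son} has recently proved
that all one-relator groups are sofic. So one would like to know which
invariants of a group force it to be sofic.

We begin with the definitions. All groups and complexes are countable.
Maps of finite sets act on the right, as in \cite{ES}. A {\em $G$-space}
is a standard probability space $(\Omega,\mu)$ with a measure preserving
right action of $G$. A function on $\Omega$ is {\em simple} if it is
measurable and takes finitely many values.

\begin{definition}\label{quasi}
Let $F\subseteq G$ be finite and $\epsilon>0$. An
{\em $(F,\epsilon)$-quasi-action} of $G$ on a nonempty finite set $A$
assigns a map $\phi(g):A\to A$ to each $g\in G$ so that
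\begin{enumerate}
\item[(a)] if $g,h\in F$, then $\phi(g)\phi(h)$ and $\phi(gh)$ differ on at
most $\epsilon|A|$ points,
\item[(b)] $\phi(1)$ moves at most $\epsilon|A|$ points,
\item[(c)] if $1\ne g\in F$, then $\phi(g)$ fixes fewer than $\epsilon|A|$
points.
\end{enumerate}
The group $G$ is {\em sofic} if these exist for all $F$ and $\epsilon$.
\end{definition}

\begin{definition}\label{action}
A $G$-space $\Omega$ is {\em sofic} (compare \cite{EL,Pau}) if for all $F$,
$\epsilon$ and every simple function $\xi$ on $\Omega$ there is an
$(F,\epsilon)$-quasi-action $(A,\phi)$ and a function $\hat\xi$ on $A$ such
that the laws of
$$
\big(\hat\xi(a\cdot\phi(g))\big)_{g\in F}
\qquad\mbox{and}\qquad
\big(\xi(\omega g)\big)_{g\in F}
$$
are $\epsilon$-close in total variation. Here $a\in A$ is uniform and
$\omega$ has law $\mu$.
\end{definition}

For a connected $2$-complex $X$ we write $b_2^{(2)}(X)$ for the second
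$\ell^2$-Betti number of its universal cover $\tilde X$, see \cite{Luck}.
It vanishes exactly when $\tilde X$ carries no nonzero square summable
$2$-cycle supported on finitely many orbits of cells.

Our main result, Theorem~\ref{main}, says that {\em if $b_2^{(2)}(X)=0$,
then $\pi_1(X)$ is sofic and every $\pi_1(X)$-space is sofic}. The
presentation complexes of torsion-free one-relator groups have this
property \cite{DL}, so we recover the main case of Son's theorem. Son works
with reducible presentations and adds one relator at a time. We assume
nothing about the form of the relators. The same vanishing condition is
central in the work of Jaikin-Zapirain and Linton on coherence \cite{JLi}.

\begin{remark}
Neither hypothesis can be dropped. Let $G$ be a non-sofic group with a
finite two-dimensional classifying space. Then $G$ shows that dimension
two alone is not enough. The group $G\times\Z$ is three-dimensional, all of
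its $\ell^2$-Betti numbers vanish, and it is not sofic.
\end{remark}

In Section~\ref{s-criterion} we reduce soficity to a linear problem. The
colouring and the gluing equations used there are modelled on the last
part of Agol's proof of the virtual Haken conjecture \cite{Agol}. The use
of partially commuting permutations comes from the special cube complexes
of Haglund and Wise \cite{HW}. In Section~\ref{s-indicable} we solve the
linear problem for locally indicable groups. We first solve it in the
division ring of Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JL} and then
truncate the solution at random places. The induction is a variant of the
one of Dicks, Herbera and S\'anchez \cite{DHS}. In Section~\ref{s-complexes}
we remove the assumption of local indicability with Howie's towers
\cite{How}.

\section{A criterion for soficity}\label{s-criterion}
An {\em edge} is an ordered pair $(x,y)$ of elements of $G$. Loops are
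allowed. Let $C$ be the $\Q$-vector space whose basis is the set of edges.
With $g(x,y)=(gx,gy)$ it is a free left $\Q G$-module on the edges $(1,g)$.
We define $\partial:C\to\Q G$ by $\partial(x,y)=y-x$.

\begin{definition}\label{flow}
Let $F\subseteq G$ be finite, $1\in F$. An {\em $(F,\epsilon)$-flow}
consists of a $G$-space $\Omega$, a set $P\subseteq\Omega$ with
$\mu(P)<\epsilon$ and simple functions $c_g:\Omega\to C$ for
$g\in F\cdot F$, such that $\partial c_g(\omega)=g-1$ for all $\omega$, and
\begin{equation}\label{cocycle}
c_{gh}(\omega)=c_g(\omega)+g\,c_h(\omega g)
\qquad\mbox{for }g,h\in F,\ \omega\notin P.
\end{equation}
\end{definition}

\begin{theorem}\label{criterion}
Suppose that the torsion-free group $G$ has an $(F,\epsilon)$-flow for
all $F$ and $\epsilon$. Then $G$ is sofic and every $G$-space is sofic.
\end{theorem}

\proof
Fix a $G$-space with a simple function $\xi$, and an $(F,\epsilon)$-flow.
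Multiplying the two spaces with each other and with a Bernoulli shift, we
may assume that $\xi$ and the flow live on the same space $\Omega$, and
that the action is free. Let $N\ge1$ be a common denominator for the
coefficients of all the chains $c_g(\omega)$.

Choose a left invariant metric $d$ on $G$ with finite balls. Choose $\rho$
so large that the ball $B$ of radius $\rho/2$ about $1$ contains
$F\cdot F$, the endpoints of the edges of all $c_g(\omega)$ for
$g\in F\cdot F$, and those of all $g\,c_h(\omega)$ for $g,h\in F$. A subset
of $G$ is {\em small} if its diameter is at most $\rho$. In the rest of the
proof we only use edges $(x,y)$ with $d(x,y)\le\rho$.

\vskip5pt\noindent{\bf Step 1.}
{\it We let the edges act on divisors.}
\vskip5pt
A {\em divisor} is an element $D$ of $(\Z/(N+1))G$ with small support and
with coefficient sum $N$. Its support is finite and nonempty, so the
torsion-free group $G$ acts freely on the divisors. There are finitely many
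orbits.

An edge $e$ is {\em available} at $D$ if the support of $D$ and the
endpoints of $e$ together form a small set. Then $D\pm\partial e$ are
divisors at which $e$ is available. Two edges are {\em close} if their
endpoints together form a small set. We shall use the following fact.
\begin{enumerate}
\item[$(*)$] If $e$ is available at $D$ and $f$ is close to $e$, then $f$ is
available at $D$ if and only if it is available at $D+\partial e$.
\end{enumerate}
Indeed, both conditions say that the support of $D$ and the endpoints of $e$
and $f$ together form a small set.

Two distinct edges are {\em neighbours} if they are available at a common
divisor. Distinct close edges are neighbours. The initial points of
neighbours are at distance at most $2\rho$.

\vskip5pt\noindent{\bf Step 2.}
{\it For each $\omega\in\Omega$ we give every edge a colour, a type and a
class.}
\vskip5pt
A Borel graph of bounded degree has a proper Borel colouring with finitely
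many colours \cite{KST}. So there is a simple function $\kappa$ on $\Omega$
such that $\kappa(\omega x)\ne\kappa(\omega)$ whenever $0<d(1,x)\le4\rho$.
We refine it so that $\kappa(\omega)$ determines $\xi(\omega)$, all
$c_g(\omega)$, and whether $\omega\in P$.

Fix $\omega$ and an edge $e=(x,y)$. The {\em colour} of $e$ is the pair
$(\kappa(\omega x),x^{-1}y)$. An edge and its neighbours have pairwise
distinct colours. We number the possible colours $1,\dots,n$.

The {\em type} of $e$ is the list of the colours of $e$ and of its
neighbours. The {\em class} of $e$ is defined by downward induction on the
colour. It is the list of the types of $e$ and of its neighbours, together
with the classes of those neighbours whose colour is larger than that of
$e$. In both lists an edge $f$ is indexed by its relative position
$x^{-1}f$. There are finitely many types and classes. The class of $ge$ for
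$\omega$ equals the class of $e$ for $\omega g$.

We say that two types {\em commute} if for some $\omega$ they are the types
of two distinct close edges. Commuting types have different colours.
Since a type records the positions of the neighbours, we have:
\begin{enumerate}
\item[$(**)$] If the types $s,t$ commute and $e$ has type $s$, then exactly
one neighbour of $e$ has the colour of $t$, and this neighbour is close
to $e$.
\end{enumerate}

Let $D$ be a divisor and let $\beta$ assign a class to each edge available
at $D$. We say that $\omega$ {\em realizes} $(D,\beta)$ if these are the
classes given by $\omega$. The measure of the set of such $\omega$ is the
{\em weight} of $(D,\beta)$. A {\em state} is a pair of positive weight.
The group $G$ acts freely on the states, with finitely many orbits, and
preserves the weights.

\vskip5pt\noindent{\bf Step 3.}
{\it We construct a finite set $V$, assign an orbit of states to each of
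its points, and find a permutation $\sigma_s$ of $V$ for each type $s$,
with the following properties.
\begin{enumerate}
\item[(i)] The frequencies of the orbits are proportional to their weights,
up to an error as small as we wish.
\item[(ii)] If the types $s$ and $t$ commute, then so do $\sigma_s$ and
$\sigma_t$.
\item[(iii)] Let $(D,\beta)$ be a state of $v$. If no available edge has
type $s$, then $(D,\beta)$ is a state of $v\sigma_s$. If the available edge
$f$ has type $s$, then $v\sigma_s$ has a state $(D+\partial f,\beta')$.
Moreover, each edge available at $D$ and close to $f$ has the same type in
$\beta$ and $\beta'$, and it has the same class if its colour is at least
that of $f$.
\end{enumerate}}

First we choose the points and their states. A class $b$ determines the
edge $e_b$ with initial point $1$ that can carry it. Let $\Delta_b$ be the
finite set of divisors at which $e_b$ is available. Let $V_b$ be the set of
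points that have a state $(D,\beta)$ with $D\in\Delta_b$ and
$\beta(e_b)=b$. This state is unique, because the available edges have
distinct colours. So we get a map $p_b:V_b\to\Delta_b$, $v\mapsto D$.

We require that for each $b$ all fibres of $p_b$ have the same size. This
is a homogeneous linear system with integer coefficients in the numbers of
points assigned to the orbits. The weights form a positive solution.
Indeed, for every $D\in\Delta_b$ the total weight of the states
$(D,\beta)$ with $\beta(e_b)=b$ is the probability that $e_b$ has class
$b$. Rational solutions are dense among the real ones. Clearing the
denominators of a nearby rational solution we obtain a set $V$ satisfying
(i) and the condition on the fibres. Both properties survive if we replace
$V$ by several copies of itself.

Now suppose that the $\sigma_t$ have been defined for the types of colour
less than $j$, and that they satisfy (ii) and (iii). Let $Q$ be the finite
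group they generate. Replace $V$ by $V\times Q$, give $(v,q)$ the states of
$v$, and put $(v,q)\sigma_t=(v\sigma_t,q\sigma_t)$. Then (ii) and (iii)
still hold, and now $Q$ acts freely on $V$.

Let $s$ be a type of colour $j$. Let $Q_s\le Q$ be generated by those
$\sigma_t$ already defined for which $t$ commutes with $s$. Consider a class
$b$ of type $s$ with $V_b\ne\emptyset$, and write $e=e_b$. For a generator
$\sigma_t$ of $Q_s$ let $f$ be the neighbour of $e$ given by $(**)$. At a
divisor in $\Delta_b$ no available edge other than $f$ can have type $t$.
The edge $e$ is close to $f$ and has larger colour. Hence (iii) shows that
$\sigma_t$ preserves $V_b$, and that
$$
p_b(v\sigma_t)=
\begin{cases}
p_b(v)+\partial f&\mbox{if $b$ gives $f$ type $t$ and $f$ is
available at $p_b(v)$,}\\
p_b(v)&\mbox{otherwise.}
\end{cases}
$$
The right hand side depends only on $p_b(v)$, and $p_b$ is onto. So $Q_s$
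acts on $\Delta_b$ and $p_b$ is equivariant. By $(*)$ this action commutes
with the permutation $D\mapsto D+\partial e$ of $\Delta_b$.

We lift this permutation to $V_b$. Pick one $D$ from each $Q_s$-orbit. The
divisors $D$ and $D+\partial e$ have the same stabilizer. It acts freely on
their two fibres, which have the same size. So there is an equivariant
bijection from the first fibre to the second. These bijections extend
uniquely to a $Q_s$-equivariant permutation of $V_b$.

The sets $V_b$, for the classes $b$ of type $s$, are disjoint. Let $\sigma_s$
be the permutation just constructed on each of them, and the identity
elsewhere. It commutes with $Q_s$, which gives (ii). It preserves the class
of $e$. This class records the types of all neighbours of $e$ and the
classes of those with larger colour, which gives (iii). We do this for all
types of colour $j$, and the induction continues.

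\vskip5pt\noindent{\bf Step 4.}
{\it We define the quasi-action.}
\vskip5pt
Let $A$ be the set of points of $V$ that have a state with divisor
$N\cdot1$. For $a\in A$ choose $\omega_a$ realizing this state. All edges
inside $B$, including the loops, are available at $N\cdot1$. So by (i) we
may assume that the law of $(\kappa(\omega_ax))_{x\in B}$ is as close as we
wish to that of $(\kappa(\omega x))_{x\in B}$. In particular we may assume
that $\omega_a\in P$ for fewer than $\epsilon|A|$ points.

Fix $a\in A$. For an edge $e$ inside $B$ let $s(e)$ be its type for
$\omega_a$. These edges are pairwise close, so the permutations
$\sigma_{s(e)}$ commute. For an integral chain $c=\sum m_ee$ inside $B$ put
$$
a*c=a\cdot\prod_e\sigma_{s(e)}^{\,m_e}.
$$
By repeated use of (iii), the point $a*c$ has a state with divisor
$N\cdot1+\partial c$ in which each edge $e$ inside $B$ still has type
$s(e)$. (Negative exponents can be made positive by adding a common
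multiple of $N+1$ and of the orders of the permutations.)

For $g\in F\cdot F$ we define
$$
a\cdot\phi(g)=a*Nc_g(\omega_a),
$$
and for all other $g$ we let $\phi(g)$ be the identity. Let $g\in F\cdot F$.
The point $a'=a\cdot\phi(g)$ has a state with divisor $N\cdot g$, so it lies
in $A$. If $ge$ is inside $B$, then the type of $e$ for $\omega_{a'}$ is
$s(ge)$. For the loop $e=(1,1)$ this gives
\begin{equation}\label{labels}
\kappa(\omega_{a'})=\kappa(\omega_ag).
\end{equation}
Hence for $g,h\in F$ we have $c_h(\omega_{a'})=c_h(\omega_ag)$, and
therefore
$$
a\cdot\phi(g)\phi(h)=a*N\big(c_g(\omega_a)+g\,c_h(\omega_ag)\big).
$$
If $\omega_a\notin P$, then this equals $a\cdot\phi(gh)$ by
(\ref{cocycle}). In this case (\ref{cocycle}) also gives $c_1(\omega_a)=0$.
So conditions (a) and (b) of Definition~\ref{quasi} hold. If $1\ne g\in F$,
then $\kappa(\omega_ag)\ne\kappa(\omega_a)$, so by (\ref{labels}) the map
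$\phi(g)$ has no fixed points. This gives (c).

Finally put $\hat\xi(a)=\xi(\omega_a)$. By (\ref{labels}) we have
$\hat\xi(a\cdot\phi(g))=\xi(\omega_ag)$ for $g\in F$, so the condition of
Definition~\ref{action} holds as well. \qed

\section{Locally indicable groups}\label{s-indicable}
In this section $G$ is {\em locally indicable}: each of its nontrivial
finitely generated subgroups maps onto $\Z$. In particular it is
torsion-free. Let $\U(G)$ be the algebra of operators affiliated with the
von Neumann algebra of $G$, and let $\D(G)$ be the division closure of
$\Q G$ in $\U(G)$. We need one deep result, the theorem of Jaikin-Zapirain
and L\'opez-\'Alvarez \cite{JL} that {\em $\D(G)$ is a division ring}. We
also use the following standard facts, see \cite[Chapters 8 and 10]{Luck}
and \cite{JL}.

\begin{enumerate}
\item[(D1)] The Betti number $b_2^{(2)}(G)$ is the dimension of
${\rm Tor}_2^{\Q G}(\D(G),\Q)$ over $\D(G)$.
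\item[(D2)] If $H\le G$, then $\D(H)\subseteq\D(G)$. If $g_1,\dots,g_m$ lie
in distinct left cosets of $H$ and $\sum g_id_i=0$ with $d_i\in\D(H)$, then
all $d_i$ are zero. (Multiply on the right by a non-zero-divisor of the von
Neumann algebra of $H$ that makes the $d_i$ bounded, and compare Fourier
coefficients.)
\item[(D3)] Let $\psi:H\to\Z$ be onto, with kernel $H_0$, and let
$\psi(t)=1$. By (D2), $\D(H_0)$ and $t^{\pm1}$ generate a skew Laurent
polynomial ring. Its Ore division ring of fractions is $\D(H)$, which
therefore embeds in the skew Laurent series ring. So each $d\in\D(H)$ has
an expansion $\sum_{k\ge k_0}d^{(k)}$ with $d^{(k)}\in t^k\D(H_0)$. We call
the $d^{(k)}$ the {\em components} of $d$.
\end{enumerate}

We shall describe the elements of $\D(G)$ by formal expressions, defined
recursively. A {\em term} is an expression
$m=\lambda g\,u_1^{-1}\cdots u_p^{-1}$, where $\lambda\in\Q$, $g\in G$,
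$p\ge0$, and the $u_i$ are sums with nonzero value in $\D(G)$. A {\em sum}
is an expression $u=m_1+\dots+m_q$, where $q\ge0$ and the $m_i$ are terms.

We can conjugate an expression by conjugating all group elements in it.
This lets us move group elements to the left, so a product of terms can be
written as a term. Hence the values of sums form a division ring, and every
element of $\D(G)$ is the value of a sum.

For an ordinal $\alpha$ let $\<\alpha\>$ be the $\alpha$-th power of the
first infinite ordinal, and let $\oplus$ be the natural sum of ordinals.
The operation $\oplus$ is commutative, associative and strictly monotone.
We have $\alpha\le\<\alpha\>$, and the ordinals below $\<\alpha\>$ are closed
under $\oplus$. The {\em complexity} of a term or a sum is defined by
$$
|m|=\<|u_1|\>\oplus\dots\oplus\<|u_p|\>,
\qquad
|u|=\<|m_1|\>\oplus\dots\oplus\<|m_q|\>.
$$
Conjugation preserves it, and $|mm'|=|m|\oplus|m'|$ for terms. The
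complexity of a sum drops if we replace one of its terms by finitely many
terms of smaller complexity, or by none.

A nonempty sum is {\em normal} if its first term has $g=1$ and all the sums
inverted in its terms are normal. By induction, moving group elements to
the left, we can rewrite any nonempty sum as a group element times a normal
sum of the same complexity.

\begin{lemma}\label{complexity}
Let $\psi:H\to\Z$ be onto, with kernel $H_0$. Let $u$ be a normal sum whose
group elements all lie in $H$, but not all in $H_0$. Then every component
of the value of $u$ is the value of a sum of complexity less than $|u|$.
\end{lemma}

\proof
We use induction on the length of the expression. Call a term
$m=\lambda g\,u_1^{-1}\cdots u_p^{-1}$ of $u$ {\em pure} if all group
elements occurring in the $u_i$ lie in $H_0$. A pure term is concentrated
in degree $\psi(g)$.

Suppose that $m$ is not pure, and consider any $u_i$ that involves an
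element outside $H_0$. By induction its components are given by sums of
complexity less than $|u_i|$. If $w$ is the lowest nonzero one, then
$$
u_i^{-1}=\sum_{l\ge0}\big(-w^{-1}(u_i-w)\big)^lw^{-1}.
$$
So each component of $u_i^{-1}$ is a finite sum of products whose factors
are $\pm w^{-1}$ and terms of components of $u_i$. All these factors have
complexity below $\<|u_i|\>$, and hence so do the products. Multiplying out,
we see that each component of $m$ is a finite sum of terms of complexity
less than $|m|$.

Thus we get a component of $u$ by keeping or deleting each pure term, and
replacing every other term by terms of smaller complexity. If some term is
not pure, the complexity drops. If all terms are pure, then the first has
degree $0$ and some other has nonzero degree. One of these two is deleted,
and the complexity drops again. \qed

\vskip5pt
The next lemma replaces a solution in $\D(G)$ by a random solution in
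$\Q G$. The point is that the errors occur only on a sparse set.

\begin{lemma}\label{truncation}
Suppose that $d_1,\dots,d_q\in\D(G)$ satisfy finitely many equations
$$
\sum_ja_{ij}d_j=b_i,\qquad a_{ij},b_i\in\Q G.
$$
Then for every $\epsilon>0$ there is a $G$-space $\Omega$, a set
$P\subseteq\Omega$ with $\mu(P)<\epsilon$ and simple functions
$T_j:\Omega\to\Q G$ such that, for all $i$ and $\omega$, the error
$$
\sum_ja_{ij}T_j(\omega)-b_i
$$
is supported in $\{y\in G:\omega y^{-1}\in P\}$.
\end{lemma}

\proof
If $d_j=0$ we put $T_j=0$ and omit it. Write each remaining $d_j$ as the
value of a sum $u_j$. We use transfinite induction on
$\<|u_1|\>\oplus\dots\oplus\<|u_q|\>$, for all systems and all $\epsilon$ at
once. Absorbing group elements into the $a_{ij}$ we may assume that the
$u_j$ are normal. Let $H$ be generated by the group elements occurring in
them. If $H$ is trivial, then $d_j\in\Q$ and we take $T_j=d_j$. Otherwise we
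choose a surjection $\psi:H\to\Z$.

We may assume that $a_{ij},b_i\in\Q H$. Indeed, write
$a_{ij}=\sum_gg\,a_{ijg}$ and $b_i=\sum_gg\,b_{ig}$, where $g$ runs over
finitely many left coset representatives and $a_{ijg},b_{ig}\in\Q H$. By
(D2) we have $\sum_ja_{ijg}d_j=b_{ig}$ for all $i$ and $g$. If a set $P$
works for this system, then $\bigcup_gPg^{-1}$ works for the original one.

Choose $R$ such that the components of the $a_{ij}$ and $b_i$ have degrees
in $[-R,R]$. Choose an integer $L$ with $(2R+1)/L<\epsilon/2$. Comparing
components we get
\begin{equation}\label{components}
\sum_j\sum_{k\le L}a_{ij}^{(l-k)}d_j^{(k)}=b_i^{(l)}
\qquad\mbox{for }l\le L-R.
\end{equation}
Apart from trivial equations, this is a finite system satisfied by the
finitely many nonzero $d_j^{(k)}$ with $k\le L$.

If the group elements of $u_j$ all lie in $\ker\psi$, then $d_j$ is its own
only nonzero component. To all other $u_j$ Lemma~\ref{complexity} applies,
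and by the choice of $H$ there is at least one such $u_j$. So the induction
hypothesis applies to (\ref{components}). It gives a $G$-space $\Omega'$, a
set $P'$ of measure less than $\epsilon/2$, and functions $T_{jk}$. We may
assume that $T_{jk}(\omega)$ is supported in $\psi^{-1}(k)\subseteq H$.
Indeed, restricting the $T_{jk}$ to these sets restricts the error of the
equation of degree $l$ to $\psi^{-1}(l)$.

Let $\Omega''$ be the coinduced $G$-space of all functions $f:G\to\Z/L$ with
$f(xh)=f(x)-\psi(h)$ for $h\in H$. The values on a set of left coset
representatives are independent and uniform, and the action is
$(fg)(x)=f(gx)$. On $\Omega=\Omega'\times\Omega''$ put
$\theta(\omega)=f(1)$, where $f$ is the second coordinate of $\omega$. Then
$\theta$ is uniformly distributed, and
$$
\theta(\omega h^{-1})=\theta(\omega)+\psi(h)\qquad\mbox{for }h\in H.
$$
Let $K(\omega)\in\{1,\dots,L\}$ be congruent to $-\theta(\omega)$, and define
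$$
T_j(\omega)=\sum_{k\le K(\omega)}T_{jk}(\omega),
\qquad
P=(P'\times\Omega'')\cup\theta^{-1}\big(\{-R,\dots,R\}\big).
$$
Then $\mu(P)<\epsilon$. Each error $\sum_ja_{ij}T_j(\omega)-b_i$ lies in
$\Q H$, and we look at its component of degree $l$. If $l\le K(\omega)-R$,
this is an error of the system (\ref{components}), so its support is as
required. If $l>K(\omega)+R$, it is zero. In the remaining degrees every $y$
in the support has $|\psi(y)-K(\omega)|\le R$. Then
$\theta(\omega y^{-1})\in\{-R,\dots,R\}$, so $\omega y^{-1}\in P$. \qed

\begin{theorem}\label{indicable}
Let $G$ be a locally indicable group of rational cohomological dimension at
most two, with $b_2^{(2)}(G)=0$. Then $G$ is sofic and every $G$-space is
sofic.
\end{theorem}

\proof
By Theorem~\ref{criterion} it is enough to construct an
$(F,\epsilon)$-flow. Let $Z$ be the kernel of $\partial:C\to\Q G$, so that
$$
0\to Z\to C\to\Q G\to\Q\to0
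$$
is exact. By the assumption on the dimension, $Z$ is a projective
$\Q G$-module. So there are elements $z_k\in Z$ and module maps
$z_k^*:Z\to\Q G$ such that each $z\in Z$ equals the finite sum
$\sum_kz_k^*(z)z_k$.

Write $\D=\D(G)$. The kernel of $\D\otimes_{\Q G}Z\to\D\otimes_{\Q G}C$ is
${\rm Tor}_2^{\Q G}(\D,\Q)$, which vanishes by (D1). A linear functional on
a subspace of a $\D$-vector space extends to the whole space. Hence each
$z_k^*$ extends to a $\Q G$-module map $C\to\D$. Let $d_{g,k}$ be its value
on the edge $(1,g)$. For $g,h\in F$ consider the cycle
$$
r_{g,h}=(1,g)+g(1,h)-(1,gh)\in Z.
$$
Then
$$
d_{g,k}+g\,d_{h,k}-d_{gh,k}=z_k^*(r_{g,h}).
$$
We keep only the finitely many $k$ for which some $z_k^*(r_{g,h})$ is
nonzero. Applying Lemma~\ref{truncation} to this system we obtain $\Omega$,
$P$ and functions $T_{g,k}$ for $g\in F\cdot F$.

Write $[a]_x$ for the coefficient of $x$ in $a\in\Q G$, and put
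$$
n_g(\omega)=\sum_k\sum_{x\in G}\big[T_{g,k}(\omega x)\big]_x\;xz_k.
$$
Only a fixed finite set of $x$ contributes, so $n_g:\Omega\to Z$ is a simple
function. For $g,h\in F$ we have
\begin{align*}
&n_g(\omega)+g\,n_h(\omega g)-n_{gh}(\omega)\\
&\qquad=\sum_k\sum_{x\in G}
\big[T_{g,k}(\omega x)+g\,T_{h,k}(\omega x)-T_{gh,k}(\omega x)\big]_x\;xz_k.
\end{align*}
Suppose that $\omega\notin P$. Then $(\omega x)x^{-1}\notin P$, so by the
lemma each coefficient on the right equals $[z_k^*(r_{g,h})]_x$. The right
hand side is therefore $\sum_kz_k^*(r_{g,h})z_k=r_{g,h}$. It follows that
$c_g(\omega)=(1,g)-n_g(\omega)$ satisfies (\ref{cocycle}). Since
$\partial c_g(\omega)=g-1$, this is an $(F,\epsilon)$-flow. \qed

\section{Two-complexes without $\ell^2$-cycles}\label{s-complexes}
\begin{theorem}\label{main}
Let $X$ be a connected $2$-complex with $b_2^{(2)}(X)=0$, and let
$G=\pi_1(X)$. Then $G$ is sofic and every $G$-space is sofic.
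\end{theorem}

\proof
A finitely supported cycle is square summable, so $H_2(\tilde X)=0$ and
$\tilde X$ is contractible. Hence $G$ is torsion-free, it has cohomological
dimension at most two, and $b_2^{(2)}(G)=0$. In view of
Theorem~\ref{indicable}, only the following lemma is left to prove.

\begin{lemma}
The group $G$ is locally indicable.
\end{lemma}

\proof
Replacing $X$ by a homotopy equivalent $2$-complex, we may assume that it
is simplicial. Suppose that $H\ne1$ is a finitely generated subgroup with
finite abelianization. It is a quotient of a finitely presented group with
finite abelianization. So there is a finite connected simplicial complex
$K$ with $H^1(K;\Z)=0$, and a simplicial map $K\to X$ that sends $\pi_1(K)$
onto $H$.

Consider finite simplicial complexes $Y$ of dimension at most two, equipped
with a surjective simplicial map $K\to Y$ and a simplicial map $Y\to X$
whose composition is the given map. The map to $X$ makes $\ell^2G$ a local
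coefficient system on $Y$. Call $Y$ {\em admissible} if the boundary map
$\partial_2$ of $C_*(Y;\ell^2G)$ is injective. The image of $K$ in $X$ is
admissible by hypothesis. No $Y$ has more simplices than $K$, so we can
choose an admissible $Y$ with the largest number of simplices.

The image of $\pi_1(Y)$ in $G$ contains the infinite group $H$, so
$\partial_1$ has dense range. Counting von Neumann dimensions we get
$\chi(Y)\le0$. Hence $H^1(Y;\Z)\ne0$, and $Y$ has a connected infinite cyclic
cover. The map $K\to Y$ lifts to this cover. Let $Y'$ be the image of the
lift. It maps onto $Y$, but $\pi_1(Y')\to\pi_1(Y)$ is not onto. So $Y'$ has
more simplices than $Y$.

We claim that $Y'$ is admissible. A finite chain of the cyclic cover with
coefficients in $\ell^2G$ is a Laurent polynomial $v(t)$ with coefficients
in $C_*(Y;\ell^2G)$. The boundary map of the cover is a Laurent polynomial
$\partial_2(t)$ with $\partial_2(1)=\partial_2$. Suppose that
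$\partial_2(t)v(t)=0$ and $v\ne0$. Write $v(t)=(t-1)^kw(t)$ with
$w(1)\ne0$. Then $\partial_2(t)w(t)=0$, so $\partial_2w(1)=0$, which is
impossible. This proves the claim and contradicts the choice of $Y$. The
lemma follows, and with it Theorem~\ref{main}. \qed

\begin{theorem}\label{deficiency}
Suppose that $G$ has a presentation with $n$ generators and $m$ relators,
where $n-m\ge1+b_1^{(2)}(G)$. Then $G$ is sofic and every $G$-space is
sofic. In particular this holds for all groups of deficiency one with
$b_1^{(2)}(G)=0$.
\end{theorem}

\proof
Since $n>m$, the group is infinite. For the presentation complex $X$ the
Euler--Poincar\'e formula gives
$$
1-n+m=b_2^{(2)}(X)-b_1^{(2)}(G).
$$
Hence $b_2^{(2)}(X)=0$, and Theorem~\ref{main} applies. \qed

\end{document}
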